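\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Def}{\mathrm{Def}}
\newcommand{\R}{\mathbb{R}}

\title{The deformation space of hyperbolic cone structures\\ on a 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study hyperbolic cone structures with cone angles at most $2\pi$ on a closed 3-manifold, orientable or not. We prove that any two of them are joined by a cone deformation and, more generally, that the space of these structures is weakly contractible up to subdivision. Cones on projective planes are allowed. It follows that every hyperbolic Dehn filling, however short its slopes, is reached from the complete structure by a cone deformation, if one admits additional singular edges whose angles stay arbitrarily close to $2\pi$.
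\end{abstract}

\section{Introduction}

Let $M$ be a closed hyperbolic 3-manifold obtained by Dehn filling a hyperbolic manifold $N$ of finite volume. Thurston showed in \cite{Thurston} that the complete structure of $N$ deforms to cone structures on $M$ with small cone angles along the cores of the filling. Dur\'an Batalla and Porti treated non-orientable cusps in \cite{DP}. Such a cusp has two fillings, and one of them produces two points whose link is a projective plane.

These results are local. One would like to continue the deformation until it arrives at the hyperbolic structure of $M$. Hodgson and Kerckhoff proved in \cite{HK1} that cone angles at most $2\pi$ are local parameters; see Montcouquiol and Weiss \cite{Montcouquiol,Weiss2} for singular graphs. Global deformations have been constructed under hypotheses that prevent the singular locus from running into itself. Kojima and Weiss \cite{Kojima,Weiss1} assume that the angles are at most $\pi$. Hodgson and Kerckhoff \cite{HK2} reach the angle $2\pi$ for a slope of normalized length at least $7.515$, and Bromberg \cite{Bromberg} drills geodesics that have very large tubes.

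We remove all such hypotheses, at the price of enlarging the singular locus. By a \emph{closed hyperbolic conifold} we mean a connected space glued from finitely many compact hyperbolic tetrahedra, in which the link of every point is homeomorphic to $S^2$ or $P^2$.

\begin{theorem}\label{thm:path}
Let $C_0$ and $C_1$ be homeomorphic closed hyperbolic conifolds with cone angles at most $2\pi$. They are joined by a path $C_t$ of hyperbolic conifolds with cone angles at most $2\pi$, such that:
\begin{enumerate}[(a)]
\item $C_t$ is obtained by varying continuously the edge lengths of a single triangulation;
\item the singular locus is the same graph for all $t\in(0,1)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is the statement for any number of parameters: after subdivision, every sphere of structures bounds a ball. For Dehn filling, the additional singular edges can be made arbitrarily weak.

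\begin{theorem}\label{thm:filling}
Let $M$ be a closed hyperbolic 3-manifold, orientable or not, and let $\Sigma\subset M$ be a link whose complement $N$ is hyperbolic of finite volume. For every $\varepsilon>0$ there are a path $C_t$, $t\in(0,1]$, of hyperbolic cone structures on $M$ with angles at most $2\pi$, and a continuous non-decreasing surjection $\alpha\colon[0,1]\to[0,2\pi]$, such that:
\begin{enumerate}[(a)]
\item $C_t$ converges to $N$ as $t\to0$, and $C_1$ is the non-singular structure of $M$;
\item the cone angles along $\Sigma$ are within $\varepsilon$ of $\alpha(t)$, and all other cone angles exceed $2\pi-\varepsilon$.
\end{enumerate}
\end{theorem}

Here $\Sigma$ need not be isotopic to a geodesic link. The auxiliary graph is essential to our method. We do not obtain a deformation that is singular along $\Sigma$ alone, nor one in which all the angles are monotone.

The proof has the form of an $h$-principle \cite{Gromov}. We first solve the problem with piecewise Riemannian metrics that satisfy the angle condition and no curvature condition. Replacing small tetrahedra by hyperbolic ones gives angles that exceed $2\pi$ only slightly. We then pass to the graph of a convex function, which is locally a polyhedral hypersurface in $\mathbb H^4$, and this removes the excess.

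The closest earlier work is that of Petrunin \cite{Petrunin}, who approximates a given Riemannian metric by polyhedral metrics with a lower curvature bound. The use of convex polyhedra to control the sign of the curvature is his. What we need in addition is to work in families, to allow large singularities, and to recover the prescribed structures exactly. Lebedeva, Matveev, Petrunin and Shevchishin \cite{LMPS} go in the opposite direction, from polyhedral to smooth metrics. Existence of cone structures on closed oriented manifolds is known, see Souto \cite{Souto}. For surfaces, our convex graphs are analogous to Fillastre's Fuchsian polyhedra \cite{Fillastre}, and Prosanov \cite{Prosanov} contracts loops of cone metrics after adding vertices.

Section~\ref{S:def} introduces the deformation space. Section~\ref{S:links} solves the problem on the links of the vertices, and Section~\ref{S:formal} constructs the piecewise Riemannian metrics. The convex graphs occupy Section~\ref{S:lift}, where Theorem~\ref{thm:main} is proved. We deduce Theorem~\ref{thm:filling} in Section~\ref{S:filling}, and close with an example in Section~\ref{S:example}.

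\section{Deformation space from compact triangulations}\label{S:def}

Let $X$ be a compact connected 3-dimensional polyhedron in which every point has link $S^2$ or $P^2$. We realize $X$ in an affine hyperplane of some $\R^q$ that misses the origin. Triangulations are linear, so any two have a common subdivision. For a simplex $\sigma$, write $\hat\sigma$ for the cone over $\sigma$ and $V_\sigma$ for its linear span.

It is convenient to encode edge lengths by quadratic forms, because forms restrict to subdivisions.

\begin{definition}
A \emph{hyperbolic structure} $Q$ on a triangulation $\Delta$ of $X$ assigns to every tetrahedron $\sigma$ a quadratic form of signature $(3,1)$ on $V_\sigma$ that is negative on $\sigma$. The forms are required to agree on the spans of common faces.
\end{definition}

Radial projection to $\{Q=-1\}$ turns each $\sigma$ into a compact hyperbolic tetrahedron, and each segment into a geodesic. The structure $Q$ is equivalent to the list of edge lengths together with the numbers $Q(v)<0$ at the vertices. The latter are arbitrary and do not affect the isometry type. The \emph{cone angle} of an edge is the sum of the dihedral angles around it.

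\begin{definition}
The \emph{deformation space} $\Def(X,\Delta)$ is the set of hyperbolic structures on $\Delta$ whose cone angles are all at most $2\pi$.
\end{definition}

If $\Delta'$ subdivides $\Delta$, restriction gives an inclusion $\Def(X,\Delta)\subset\Def(X,\Delta')$. Throughout, $B$ is a closed ball of dimension $m\ge0$, with $\partial B=\emptyset$ when $m=0$. All families are continuous.

\begin{theorem}\label{thm:main}
Every map $\partial B\to\Def(X,\Delta)$ extends to a map $B\to\Def(X,\Delta')$, for some subdivision $\Delta'$ of $\Delta$. The extension can be chosen so that the singular locus is constant on the interior of $B$.
\end{theorem}

Homeomorphic 3-dimensional complexes have isomorphic subdivisions \cite{Brown}. Hence the conifolds of Theorem~\ref{thm:path} are two points of some $\Def(X,\Delta)$, and that theorem is the case $m=1$.

\section{Deformations of the links}\label{S:links}

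Let $L$ be a triangulation of $S^2$ or $P^2$. For $k\ge0$, let $S_k(L)$ be the set of edge lengths $\ell$ with the following properties: each triangle is realized as a non-degenerate convex triangle of curvature $k$, and the total angle $\theta_v$ at each vertex is at most $2\pi$.

We parametrize such a triangle by barycentric coordinates, followed by radial projection to the sphere when $k>0$. A subdivision $L'$ of $L$ is then geodesic. This gives maps $S_k(L)\to S_k(L')$ that are jointly continuous in $(k,\ell)$. Our aim is the analogue of Theorem~\ref{thm:main} for spherical surfaces.

\begin{proposition}\label{prop:links}
Every map $\partial B\to S_1(L)$ extends to a map $B\to S_1(L')$, for some subdivision $L'$ of $L$.
\end{proposition}

\subsection{Euclidean structures}

We begin with curvature zero. The idea is to flatten a metric conformally, as in Troyanov's theorem \cite{Troyanov}, while keeping the triangulation under control.

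\begin{lemma}\label{lem:euclid}
Let $m\geq1$. Every map $\partial B\to S_0(L)$ extends to a map $B\to S_0(L')$, for some subdivision $L'$ of $L$.
\end{lemma}

\begin{proof}
\emph{A curved extension.} Consider the pairs $(\ell,\beta)$, where $\ell$ assigns a positive number to each edge and $\beta$ assigns an angle in $(0,\pi)$ to each corner. We require that the angles add up to $\pi$ in each triangle, and to at most $2\pi$ at each vertex. No relation between $\ell$ and $\beta$ is imposed, so these pairs form a convex set. The given family therefore extends to a family of pairs over $B$.

For a vertex $v$ of a triangle $T$, let $g_{T,v}$ be the constant metric on $T$ in which the two sides at $v$ have the lengths given by $\ell$ and meet at the angle given by $\beta$. Using the barycentric coordinates $\lambda_v$, put
\[
g|_T=\sum_{v\in T}\lambda_v\,g_{T,v}.
\]
These metrics agree along the edges and have corner angles $\beta$. Over $\partial B$ they are the given Euclidean metrics.

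Let $\nu$ be the sum, over all triangles $T$, of the Gaussian curvature measure of $T$ and the geodesic curvature measure of its three sides. The angles of each triangle add up to $\pi$, so $\nu(L)=0$ by the Gauss--Bonnet formula.

\emph{Flattening.} By the trace inequality, $\nu$ is a bounded functional on $W^{1,1}(L)$, and as such it depends continuously on $p\in B$. Hence there is a unique $\varphi\in W^{1,2}(L)$ of mean zero with
\begin{equation}\label{eq:poisson}
\int\langle d\varphi,d\zeta\rangle\,dA=-\int\zeta\,d\nu\qquad\text{for all }\zeta\in W^{1,2}(L),
\end{equation}
and it depends continuously on $p$. In piecewise linear charts, this is a uniformly elliptic equation in divergence form with bounded coefficients, whose right-hand side is the divergence of a bounded vector field. By Meyers' estimate \cite{Meyers}, the solutions are bounded in $W^{1,s}$ for some $s>2$, uniformly in $p$. Since $W^{1,s}$ embeds compactly in $C^0$, the function $\varphi$ is continuous on $L\times B$. It vanishes over $\partial B$.

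Orient a triangle $T$. Write $g=|\omega|^2$, where $\omega=\omega_1+i\omega_2$ is the positive orthonormal coframe obtained by the Gram--Schmidt process from the direction of one side. Then $d\omega=ia\wedge\omega$ for a real 1-form $a$, and $da$ is the curvature form. By \eqref{eq:poisson} the form $*d\varphi-a$ is closed, so it equals $d\psi$ for some $\psi\in W^{1,s}(T)\subset C^0(T)$. From the identity $d\varphi\wedge\omega=-i(*d\varphi)\wedge\omega$ we get
\[
d\big(e^{\varphi+i\psi}\omega\big)=0 .
\]
A primitive of this form is a conformal immersion $f_T\colon(T,g)\to\mathbb C$, of class $C^1$ up to the boundary. Up to an isometry of $\mathbb C$, it does not depend on the choices. If $\psi$ is normalized at one point, the argument used for $\varphi$ shows that $df_T$ is continuous on $T\times B$.

Suppose that $T$ and $T'$ share a side $e$. Orient $T\cup T'$, and start both coframes from the direction of $e$. Along $e$, the jump of $a$ is the sum of the two geodesic curvatures, so $da=\nu$ as distributions on the interior of $T\cup T'$. Thus $\psi$ can be chosen continuous across $e$. Consequently $f_T|_e$ and $f_{T'}|_e$ differ by an orientation-preserving isometry.

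\emph{Straightening.} Let $L'$ be the standard subdivision of each triangle into $n^2$ triangles. Give an edge $xy\subset T$ of $L'$ the length $|f_T(x)-f_T(y)|$. This is well defined by the previous paragraph, and over $\partial B$ it is the given length. For $n$ large, uniform continuity of $df_T$ shows that all the resulting Euclidean triangles are non-degenerate, with angles close to those of $g$.

Let $e_1,e_2,\dots$ be the edges at a vertex $x$ of $L'$, in cyclic order. Let $\epsilon_j$ be the small signed angle at $f_T(x)$ from the curve $f_T(e_j)$ to its chord. It is the same when computed on either side of $e_j$. The Euclidean angle between $e_j$ and $e_{j+1}$ is their $g$-angle plus $\epsilon_{j+1}-\epsilon_j$. The corrections cancel in the sum, so $\theta_x$ equals the total angle of $g$ at $x$, which is at most $2\pi$.
\end{proof}

\subsection{Spherical structures}

\begin{proof}[Proof of Proposition~\ref{prop:links}]
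For $m=0$, take $L'$ isomorphic to a subdivision of the icosahedral triangulation of the round $S^2$ or $P^2$. Assume now that $m\ge1$.

The angles of a triangle with given sides decrease when the curvature decreases. So we may lower $k$ from $1$ to $0$ along a collar of $\partial B$, keeping $\ell$ fixed, and then apply Lemma~\ref{lem:euclid}. We obtain a map $\Phi=(k,\ell)$ on $B$, with $\ell(p)\in S_{k(p)}(L')$ and $k=1$ on $\partial B$. It remains to make $k$ positive everywhere, since then $\sqrt k\,\ell$ is the required extension.

Let $k(p)=0$. As $\chi(L)>0$, some vertex $v_p$ has angle less than $2\pi$. For $x$ a function on the vertices, the variation $\dot\ell_{vw}=\ell_{vw}(x_v+x_w)/2$ changes the angles by
\[
\dot\theta_v=-\tfrac12\sum_w(\cot\beta_{vw}+\cot\beta'_{vw})(x_v-x_w),
\]
where $\beta_{vw}$ and $\beta'_{vw}$ are the angles opposite the edge $vw$, see Luo \cite{Luo}. This operator is symmetric, and $-\sum x_v\dot\theta_v$ is the Dirichlet integral of the piecewise affine extension of $x$. Its kernel therefore consists of the constants, and its image of all vectors with sum zero. Choose $x$ with $\dot\theta_v<0$ for all $v\ne v_p$. Adding $\partial/\partial k$ to a large multiple of this variation gives a vector $W_p$ with
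\[
dk(W_p)=1,\qquad d\theta_v(W_p)<0\quad(v\neq v_p).
\]
These inequalities, and $\theta_{v_p}<2\pi$, persist on a compact neighborhood $U_p$ of $p$ in the interior of $B$.

Choose finitely many such points $p_i$, and functions $\chi_i\ge0$ supported in $U_{p_i}$ whose sum $\chi$ is positive on $\{k=0\}$. Put $\Phi_t=\Phi+t\sum\chi_iW_{p_i}$, and fix a vertex $v$. On the union of those $U_{p_i}$ with $v_{p_i}=v$, the angle $\theta_v(\Phi)$ is bounded away from $2\pi$. Elsewhere
\[
\theta_v(\Phi_t)\le\theta_v(\Phi)-ct\chi+O(t^2\chi^2)
\]
for some $c>0$. So for small $t>0$ all angles of $\Phi_t$ are at most $2\pi$, and its curvature is positive.
\end{proof}

\section{Formal structures}\label{S:formal}

We return to dimension three, and drop the condition on the curvature.

\begin{definition}
A \emph{formal structure} on $\Delta$ is a continuous Riemannian metric on each closed tetrahedron, subject to two conditions. The metrics induced on common faces agree, and at each point of each edge the dihedral angles add up to at most $2\pi$. This sum is the \emph{formal angle}.
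\end{definition}

The \emph{data at a point} $x$ are the inner products at $x$ of the tetrahedra that contain $x$, subject to the same two conditions. Every element of $\Def(X,\Delta)$ defines a formal structure. A formal structure restricts to any subdivision, with angle $2\pi$ on the edges that are not in the old 1-skeleton.

\begin{proposition}\label{prop:formal}
Every map $\partial B\to\Def(X,\Delta)$ extends to a family of formal structures over $B$, on some subdivision of $\Delta$.
\end{proposition}

\subsection{Extension from the vertices}

Away from the vertices, the data have the following convex parametrizations.
\begin{itemize}
\item \emph{At an interior point of an edge.} Fix a vector $z$ along the edge, and a transverse vector $b_j$ in each triangle that contains it. The parameters are $|z|$, the products $\langle b_j,z\rangle$, the lengths of the components of the $b_j$ normal to $z$, and the dihedral angles. They range over a product $\mathcal E$ of open intervals, and the formal angle is a linear function on $\mathcal E$.
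\item \emph{At an interior point of a triangle.} The parameters are an inner product on its tangent plane and, for each adjacent tetrahedron, a point of $\R^2\times\R_{>0}$. This point records the tangential component and the normal length of a fixed transverse vector.
\item \emph{At an interior point of a tetrahedron.} The parameter is an inner product.
\end{itemize}

\begin{lemma}\label{lem:extend}
Let a map $\partial B\to\Def(X,\Delta)$ be given, together with an extension over $B$ of its data at every vertex. Then both extend to a family of formal structures on $\Delta$ whose formal angle is an affine function along each edge.
\end{lemma}

\begin{proof}
For an edge $e$ we are given a map $D\colon\partial(e\times B)\to\mathcal E$. Let $D^0\colon e\times B\to\mathcal E$ interpolate affinely between the two endpoints. Over $\partial B$ the difference $E=D-D^0$ vanishes at the endpoints. Its angle sum is zero, because a cone angle is constant along an edge.

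Let $p\mapsto\bar p$ retract a thin collar onto $\partial B$. Let $\chi\colon B\to[0,1]$ be supported in the collar and equal to $1$ on $\partial B$. Then $D^0(x,p)+\chi(p)E(x,\bar p)$ extends $D$ and has the same angle as $D^0$. On the collar it is close to a convex combination of $D^0(x,\bar p)$ and $D(x,\bar p)$, so it lies in $\mathcal E$.

For triangles, and then for tetrahedra, $\tau$, the data are now given on the sphere $\partial(\tau\times B)$. They take values in a convex set, hence they extend.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:formal}]
Let $v$ be a vertex with link $L$. The data at $v$ consist of a point of $S_1(L)$ and the lengths of the vectors $w-v$, for $w$ a vertex of $L$. We deform these lengths to $1$ along a collar of $\partial B$, and apply Proposition~\ref{prop:links}. The corresponding lengths for $L'$ extend by convexity. Thus the data at $v$ extend over $B$, on the cone over $L'$.

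Choose a subdivision $\Delta_1$ of $\Delta$ that refines these cones near all the vertices of $\Delta$. At a new vertex of $\Delta_1$, the data relative to $\Delta$ range over a convex set. We extend them over $B$ and restrict them to $\Delta_1$. Lemma~\ref{lem:extend} now applies to $\Delta_1$.
\end{proof}

\subsection{Approximation by hyperbolic structures}

\begin{definition}
Let $K\geq1$ and $0<h\le1$. A hyperbolic structure is \emph{$K$-regular at scale $h$} if its edge lengths lie in $[h/K,Kh]$, and its face angles and dihedral angles lie in $[1/K,\pi-1/K]$.
\end{definition}

\begin{lemma}\label{lem:approx}
Let $(g_p)_{p\in B}$ be a family of formal structures on $\Delta$ that extends a map $\partial B\to\Def(X,\Delta)$. There is $K$ such that, for all large $n$, this map extends to a family $(Q_p)_{p\in B}$ of hyperbolic structures on a subdivision, $K$-regular at scale $1/n$. The cone angles of $Q_p$ differ from the formal angles of $g_p$ by $o(1)$, uniformly as $n\to\infty$.
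\end{lemma}

\begin{proof}
Order the vertices and take the $n$-th edgewise subdivision \cite{EG}. After dilation by $n$, its tetrahedra belong to a finite set of translation classes that does not depend on $n$. Give each edge its $g_p$-length.

Let $x$ be a point of a small tetrahedron. After dilation by $n$, its edge lengths are within $o(1)$ of those given by the constant metric $g_p(x)$. The latter describe a compact family of non-degenerate Euclidean tetrahedra. So for large $n$ the lengths are realized by hyperbolic tetrahedra, uniformly regular at scale $1/n$, with dihedral angles within $o(1)$ of those of $g_p(x)$. Taking $x$ on a given edge, and summing over the boundedly many tetrahedra around it, gives the assertion on the cone angles.

Over $\partial B$ segments are geodesics, so we have recovered the given edge lengths. Finally we extend the negative numbers $Q_p(v)$ from $\partial B$ to $B$.
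\end{proof}

\section{Convex lifts}\label{S:lift}

A \emph{PL function} is a continuous function on the cone over $X$ that is linear on the cone over each simplex of some subdivision $\Delta'$. Let $Q$ be a hyperbolic structure, and let $u$ be a PL function with $u^2<-Q$ on $X$. Then $Q+u^2$ is a hyperbolic structure on $\Delta'$. Indeed, on each linear piece it is the restriction of a form of signature $(4,1)$ to the graph of $u$, which is a hyperplane containing negative vectors. We call $Q+u^2$ a \emph{lift} of $Q$.

\begin{proposition}\label{prop:lift}
Given $K$ and $\varepsilon>0$, there are $h_0,\delta_0>0$ with the following property. Let $(Q_p)_{p\in B}$ be hyperbolic structures on $\Delta$ that are $K$-regular at a scale $h\le h_0$. Assume that their cone angles are at most $2\pi+\delta_0$, and at most $2\pi$ when $p\in\partial B$. Then there is a family $(u_p)_{p\in B}$ of PL functions on a single subdivision $\Delta'$ such that the lifts
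\[
Q_p+u_p^2\quad(p\in B),\qquad\qquad Q_p+s^2u_p^2\quad(p\in\partial B,\ 0<s\le1)
\]
belong to $\Def(X,\Delta')$. All these lifts have the same singular locus, and their cone angles are within $\varepsilon$ of those of $Q_p$.
\end{proposition}

The essential point is that $\delta_0$ does not depend on $h$.

\subsection{Convex functions}

We treat two cases together. In the first, $Z$ is a hyperbolic structure that is $K$-regular at scale $h$, and $\epsilon=-1$. In the second, $Z$ is a closed triangulated spherical surface with sides and angles in $[1/K,\pi-1/K]$, and $\epsilon=h=1$. The vertex links in the first case are instances of the second. In both cases $Z$ is the level set $\langle x,x\rangle=\epsilon$ in a union of simplicial cones. Nothing is assumed about cone angles.

A PL function is \emph{$\kappa$-convex} if it is convex on each simplicial cone and, at almost every point of each face of codimension one, its derivatives along the two inward unit normals add up to at least $\kappa$.

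\begin{lemma}\label{lem:convex}
There are $C,\kappa>0$, depending only on $K$, and a $\kappa h$-convex PL function $F$ such that
\begin{equation}\label{eq:bounds}
|F(x)-\epsilon|\le Ch^2,\qquad|dF(\xi)|\le Ch
\end{equation}
for all $x\in Z$ and all unit vectors $\xi$ tangent to $Z$.
\end{lemma}

\begin{proof}
The argument is carried out first in the spherical case, and then in the hyperbolic one.

\emph{Creases around a simplex.} Let $\tau$ be a simplex. The components orthogonal to $V_\tau$ of the cones $\hat\sigma$, for $\sigma\supset\tau$, fit together into a Euclidean cone $N_\tau$. There is a $1$-convex PL function $P_\tau$ on $N_\tau$ with Lipschitz constant at most $C_0=C_0(K)$:
\begin{itemize}
\item If $\dim N_\tau\le1$, take the norm.
\item If $\dim N_\tau=2$, take a multiple of the function that is linear on each sector and equals the norm on its sides. On a sector of angle $\beta$, its inward normal derivative is $\tan(\beta/2)$.
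\item If $\dim N_\tau=3$, take a multiple of the function given by the spherical case.
\end{itemize}
By orthogonal projection we regard $P_\tau$ as a function on the star of $\tau$. For $y\in\tau$ and $x$ near $y$ we have $|P_\tau(x)|\le2C_0\,d(x,y)$.

\emph{A covering.} We choose successively small constants $r_0,r_1,\dots$, depending only on $K$, with $r_j\le r_{j-1}/2$. Call a point $y$ of a $j$-simplex $\tau$ \emph{central} if its distance to the $(j-1)$-skeleton is at least $r_{j-1}h$. Vertices are central. By regularity, barycentric coordinates are $O(1/h)$-Lipschitz on $Z$, and those of a central point at the vertices of $\tau$ are bounded below. We can therefore choose $r_j$ so that, with $\rho=\rho_y=r_jh$, the closed ball of radius $5\rho$ about $y$ lies in the open star of $\tau$.

The open balls of radius $2\rho_y$ about the central points cover $Z$. Indeed, given $x$, let $j$ be minimal such that $x$ is at distance less than $2r_jh$ from the $j$-skeleton. A nearest point of that skeleton is central, because $2r_{j-1}-2r_j\ge r_{j-1}$. Fix a finite subcover.

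\emph{The function.} On the ball of radius $5\rho$ about a chosen center $y\in\tau$, put
\[
F_y(x)=(1+4\epsilon\rho^2)\langle x,y\rangle+\frac{\rho}{4C_0}P_\tau(x).
\]
Every face that meets this ball contains $y$, so the first term has zero normal derivatives along it. Hence $F_y$ is $\rho/(4C_0)$-convex there, and it satisfies \eqref{eq:bounds} for a suitable $C$. With $d=d(x,y)$, we have $\langle x,y\rangle=\epsilon-d^2/2+O(d^4)$, so
\[
\big|F_y(x)-\epsilon-4\rho^2+d^2/2\big|\le\rho d/2+O(\rho^4).
\]
If $r_0$ is small, this gives $F_y>\epsilon$ for $d\le2\rho$, and $F_y<\epsilon$ for $d=5\rho$.

Let $F(x)$ be the maximum of those $F_y(x)$ that are defined at $x$, and extend $F$ homogeneously. Then $F>\epsilon$ on $Z$, so no $F_y$ attains the maximum near the boundary of its ball. Thus $F$ is locally the maximum of a fixed finite set of the $F_y$. It inherits from them piecewise linearity, the bounds \eqref{eq:bounds}, and $\kappa h$-convexity with $\kappa=\min_jr_j/(4C_0)$.
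\end{proof}

\subsection{The cone angles of a lift}

Let $Q$ be $K$-regular at scale $h$ on $\Delta$. Let $F$ be a $\kappa h$-convex PL function that satisfies \eqref{eq:bounds} and is linear on $\Delta'$. Take $c>0$ with $c^2F^2<-Q$. We compute the cone angle $\Theta$ of $Q+c^2F^2$ at an edge $e$ of $\Delta'$, in terms of its cone angle $\theta$ for $Q$.

Choose $x$ in the interior of $\hat e$ with $Q(x)=-1$, and a unit vector $\xi\in V_e$ orthogonal to $x$. In each tetrahedron around $e$, write vectors as $ax+b\xi+y$ with $y\perp V_e$. The components $y$ form a Euclidean cone of angle $\theta$, and
\[
Q+c^2F^2=-a^2+b^2+|y|^2+c^2\big(aF(x)+b\,dF(\xi)+P(y)\big)^2,
\]
where $P$ is piecewise linear on that cone. Dihedral angles are measured by the form induced on the orthogonal complement of $V_e$. That form is the critical value of this expression in $(a,b)$, namely
\begin{equation}\label{eq:normal}
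|y|^2+\frac{c^2}{D}P(y)^2,\qquad D=1-c^2F(x)^2+c^2dF(\xi)^2>0 .
\end{equation}
Hence $\Theta$ is the angle at the apex of the graph of $cP/\sqrt D$.

In polar coordinates write $P=h\,r f(\vartheta)$, and put $\eta=ch/\sqrt D$. The function $f$ is $\theta$-periodic and satisfies $f^2+f'^2\le C^2$. The measure $f''+f$ is non-negative, with an atom of mass at least $\kappa$ in the direction of each triangle of $\Delta$ that contains $e$. We obtain
\begin{equation}\label{eq:angle}
\Theta=\int_0^\theta\frac{\sqrt{1+\eta^2f^2+\eta^2f'^2}}{1+\eta^2f^2}\,d\vartheta
=\theta-\frac{\eta^2}{2}\int_0^\theta(f^2-f'^2)\,d\vartheta+O(\eta^4),
\end{equation}
uniformly for bounded $\theta$.

\begin{lemma}\label{lem:angles}
\begin{enumerate}[(a)]
\item If $e$ is not in the 1-skeleton of $\Delta$, then $\Theta\le2\pi$. The inequality is strict if and only if $P$ has two non-parallel creases.
\item There are $\eta_0,\delta>0$, depending only on $K$, $C$ and $\kappa$, with the following property. If $e$ is in the 1-skeleton of $\Delta$, $\eta\le\eta_0$ and $\theta\le2\pi+\delta\eta^2$, then $\Theta<2\pi$.
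\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we have $\theta=2\pi$, and $P$ is a convex function on the plane. So $\Theta$ is the perimeter of a convex spherical polygon. This is at most $2\pi$, with equality only for a lune or a hemisphere.

Suppose that (b) fails. Then there are $f_j$, $\theta_j$ and $\eta_j\to0$ with $\theta_j\le2\pi+o(\eta_j^2)$ and $\Theta_j\ge2\pi$. By \eqref{eq:angle},
\[
\theta_j\to2\pi,\qquad\limsup\int_0^{\theta_j}(f_j^2-f_j'^2)\le0 .
\]
The $f_j$ are bounded, uniformly Lipschitz, and satisfy $f_j''\ge-C$. Along a subsequence, $f_j\to f$ locally uniformly and $f_j'\to f'$ almost everywhere. The limit is $2\pi$-periodic with $f''+f\ge0$, so it is the support function of a compact convex set in the plane. The area of this set is $\frac12\int_0^{2\pi}(f^2-f'^2)\le0$.

On the other hand, each $f_j''+f_j$ has two atoms of mass at least $\kappa$ separated by a dihedral angle, which lies in $[1/K,\pi-1/K]$. These atoms persist in the limit. So the convex set has two non-parallel sides, and its area is positive. This is a contradiction.
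\end{proof}

\subsection{Lifting a family}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Apply Lemma~\ref{lem:convex} to each $Q_p$. Convexity of a function on $\hat\sigma$ does not depend on the structure. The other conclusions of the lemma involve finitely many linear pieces. With the constants $2C$ and $\kappa/2$, they hold strictly for all nearby $p$. They are also preserved by convex combinations.

A partition of unity on $B$ thus gives finitely many functions $F_i$ and a family
\[
F_p=\sum_i\chi_i(p)F_i
\]
that satisfies these conclusions strictly for $Q_p$. After a small perturbation, all the $\chi_i$ are positive everywhere. Let $\Delta'$ be a subdivision on which all the $F_i$ are linear. Let $\eta_0$ and $\delta$ be given by Lemma~\ref{lem:angles} for $K$, $2C$ and $\kappa/2$.

Fix a small $\eta_1\le\eta_0/2$, and set
\[
h_0=\eta_1/2,\qquad\delta_0=\delta\eta_1^2/2,\qquad c_*=\sqrt{1-(h/\eta_1)^2},\qquad u_p=c_*F_p .
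\]
Let $0<c\le c_*$. By \eqref{eq:bounds}, both $1-c^2F_p(x)^2$ and the number $D$ in \eqref{eq:normal} differ from $1-c^2$ by at most $C'h^2$, where $C'=C'(K)$. Moreover $h^2\le\eta_1^2(1-c^2)$. If $C'\eta_1^2\le\frac12$, both numbers lie between $\frac12(1-c^2)$ and $\frac32(1-c^2)$. In particular the lift $Q_p+c^2F_p^2$ is defined. Since $c_*^2\ge\frac34$, at every edge we have
\[
\eta\le\sqrt2\,\eta_1\quad\text{for }c\le c_*,\qquad\qquad\eta\ge\eta_1/\sqrt2\quad\text{for }c=c_* .
\]
The hypothesis $\theta\le2\pi+\delta\eta^2$ therefore holds for $c=c_*$ and all $p$. For $p\in\partial B$ it holds for every $c$. By Lemma~\ref{lem:angles}, all the lifts in the statement lie in $\Def(X,\Delta')$. By \eqref{eq:angle}, the angles change by less than $\varepsilon$ if $\eta_1$ is small in terms of $K$ and $\varepsilon$.

Finally, the creases of $F_p$ are the triangles of $\Delta$ together with all the creases of all the $F_i$. They do not depend on $p$. By Lemma~\ref{lem:angles}, neither does the singular locus.
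\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:formal}, and then Lemma~\ref{lem:approx}. The constant $K$ does not depend on $n$, so for large $n$ the family $Q_p$ satisfies the hypotheses of Proposition~\ref{prop:lift}. Attach a collar $\partial B\times[0,1]$ to $B$ along $\partial B\times\{1\}$. Take $Q_p+u_p^2$ on $B$, and $Q_p+s^2u_p^2$ on the collar. At $s=0$ this is the given family.
\end{proof}

\section{Dehn filling}\label{S:filling}

Let $N$ be a non-compact hyperbolic 3-manifold of finite volume. Fill each orientable cusp with a solid torus. Fill each non-orientable cusp either with a solid Klein bottle or with the disc orbi-bundle of \cite{DP}, which is the quotient of a solid torus by an involution with two fixed points. Call the result $X$, and let $\Sigma$ be the union of the cores.

For small $\alpha>0$ there is a hyperbolic conifold structure $N_\alpha$ on $X$ with singular locus $\Sigma$ and cone angle $\alpha$. It depends continuously on $\alpha$, and converges to $N$ in the pointed sense as $\alpha\to0$. This is due to Thurston \cite[Chapters 4 and 5]{Thurston} for orientable $N$, and follows from \cite[Sections 3 and 5]{DP} in general. Theorem~\ref{thm:path} continues this deformation to any other structure on $X$ with angles at most $2\pi$.

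To control the angles when $X$ is a manifold, we replace Proposition~\ref{prop:links} by a theorem of Cairns \cite{Cairns}. It states that two geodesic triangulations of the round sphere, isomorphic by an orientation-preserving map, are joined by a path of geodesic triangulations.

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
Fix a small $\alpha_0$. View $N_{\alpha_0}$ and the non-singular structure as points of one $\Def(M,\Delta)$, at times $0$ and $1$ respectively. Let $\alpha(t)$ increase linearly from $\alpha_0$ to $2\pi$ on $[0,\frac12]$, and stay equal to $2\pi$ afterwards. We construct a path of formal structures with angle $\alpha(t)$ on $\Sigma$ and $2\pi$ elsewhere.

At a vertex on $\Sigma$, the initial data are isometric to the product of $\R$ with a cone of angle $\alpha_0$. Divide that cone into three equal sectors, and subdivide the tetrahedra at the vertex accordingly. For $t\le\frac12$, open each sector to the angle $\alpha(t)/3$ by the linear map that preserves length on its two sides. At the other vertices of $\Delta$, keep the data constant for $t\le\frac12$.

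At times $\frac12$ and $1$, the data at each vertex have all angles equal to $2\pi$. They are therefore induced by homeomorphisms to $\R^3$ that are linear on each simplicial cone, and we may take these to have the same orientation. Each homeomorphism amounts to a geodesic triangulation of the sphere together with a positive number for each vertex. By Cairns' theorem, the two sets of data are joined through data with all angles $2\pi$.

Choose $\Delta_1$ as in the proof of Proposition~\ref{prop:formal}. At its new vertices, interpolate linearly in the convex parameters of Section~\ref{S:formal} during $[0,\frac12]$, and keep the data constant afterwards. Every edge of $\Delta_1$ now has the desired angle at both endpoints. Lemma~\ref{lem:extend} gives that angle along the whole edge.

Lemma~\ref{lem:approx} and Proposition~\ref{prop:lift} change the angles by arbitrarily small amounts. So the proof of Theorem~\ref{thm:main} yields a path from $N_{\alpha_0}$ to the non-singular structure that satisfies (b), with $\alpha$ constant on the two collars. We precede it by the path $N_\alpha$, $0<\alpha\le\alpha_0$, and reparametrize.
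\end{proof}

\begin{corollary}
Let $M_0$ and $M_1$ be closed hyperbolic 3-manifolds, both orientable or both non-orientable. There is a cusped hyperbolic manifold that deforms to each of them through cone structures with angles at most $2\pi$.
\end{corollary}

\begin{proof}
By Lickorish \cite{Lickorish1,Lickorish2}, both are obtained by surgery on links in $S^3$, or both by surgery on links in the twisted $S^2$-bundle over the circle. Making the two links disjoint shows that $M_0$ and $M_1$ are fillings of one compact manifold. By Myers \cite{Myers} and Thurston's hyperbolization theorem, this manifold contains a knot with hyperbolic complement. Apply Theorem~\ref{thm:filling} twice.
\end{proof}

\section{Example: A filling of the Gieseking manifold}\label{S:example}

Let $N$ be the Gieseking manifold, and let $X$ be its filling by the disc orbi-bundle. The orientation covering of $N$ is the complement of the figure eight knot, and it is filled along the meridian. So $X$ is the quotient of $S^3$ by an involution with two fixed points. Such an involution is conjugate to a linear one \cite{Livesay}, hence $X$ is the suspension of $P^2$. The structures $N_\alpha$ lift to the cone structures on the figure eight knot studied by Hilden, Lozano and Montesinos \cite{HLM}, see \cite[Section 6]{DP}. That family collapses at $\alpha=2\pi/3$.

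The same space has a quite different structure. The boundary of a compact regular cross-polytope in $\mathbb H^4$ consists of sixteen regular tetrahedra, four around each edge. Its quotient by
\[
(x_1,x_2,x_3,x_4)\mapsto(-x_1,-x_2,-x_3,x_4)
\]
is a conifold $C(\ell)$ homeomorphic to $X$, where $\ell$ is the edge length. Its cone angles lie between $4\pi/3$ and $4\arccos\frac13$.

Here a lift can be written down. Let $F$ be linear on each tetrahedron and equal to $-1$ at the vertices. The lift of $C(\ell)$ by $cF$ is $C(\ell_c)$, where
\[
\cosh\ell_c=\frac{\cosh\ell-c^2}{1-c^2}.
\]
As $c$ increases to $1$, the conifold grows and its cone angles decrease. By Theorem~\ref{thm:path}, every $C(\ell)$ is reached from the Gieseking manifold by a deformation that does not collapse and whose cone angles never exceed $2\pi$.

\end{document}
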